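\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H_+}
\newcommand{\Hm}{\mathbb H_-}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\sB}{\mathsf B}
\newcommand{\sV}{\mathsf V}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\eps}{\varepsilon}

\title{Critical prewetting in the 2d Ising model, uniformly in the volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the layer of unstable $-$ phase along a wall in the two-dimensional Ising model, at any $\beta>\beta_{\rm c}$, as the magnetic field $h$ decreases to $0$. Ioffe, Ott, Shlosman and Velenik proved that the boundary of this layer converges to a Ferrari--Spohn diffusion in boxes of size proportional to $1/h$. We prove convergence in every domain that is large on the scale $h^{-2/3}\times h^{-1/3}$. For rectangles this condition is necessary. It allows $h$ to vanish arbitrarily slowly, and it allows the thermodynamic limit to be taken first. We also prove convergence to four independent Ferrari--Spohn diffusions along the flat sides of the Schonmann--Shlosman droplet. The proofs give height tails that are uniform in the volume, and the exact asymptotics of the mean thickness of the layer.
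\end{abstract}

\maketitle

\section{The model and the results}

\subsection{Introduction}

A wall that favors one of two coexisting phases can be covered by a layer of that phase whose thickness diverges with the size of the system. If a weak bulk field makes the favored phase unstable, the thickness becomes finite, and it diverges again as the field is switched off. This is \emph{critical prewetting}. For the planar Ising model in a field $h>0$ above a wall of $-$ spins, the balance between entropic repulsion and the cost of the unstable phase predicts a thickness of order $h^{-1/3}$ and a correlation length of order $h^{-2/3}$. Neither scale involves the size of the system.

The prediction was first confirmed for random walks with an area tilt \cite{AS,HV}. Their scaling limit was identified in \cite{ISV} as a diffusion introduced by Ferrari and Spohn \cite{FS}, and the same limit was conjectured for the Ising model in \cite[Conjecture~3.2]{IV}. For that model, Velenik \cite{V} obtained the exponent $1/3$ in an averaged sense, up to logarithms. The sharper results concern a box of size $N$ with $h=\lambda/N$. In that setting, Ganguly and Gheissari \cite{GG} determined the order of the one-point tails, of the area and of the maximum, and Ioffe, Ott, Shlosman and Velenik \cite{IOSV} proved convergence to the Ferrari--Spohn diffusion. Such limits have since been obtained for level lines of the low-temperature Discrete Gaussian model near the sides of a box; see \cite{CL} and the references there. To our knowledge, \cite{IOSV} has remained the strongest convergence result for the Ising model.

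We solve the first two open problems listed in \cite[Section~1.5]{IOSV}. The first is to remove the relation between $h$ and $N$, and in particular to treat the half-plane. The second concerns a square with $-$ boundary condition on all sides. There, a sufficiently strong field of order $1/N$ creates a droplet of $+$ phase pressed against the four walls \cite{SS}, and the problem is to find the fluctuations of its flat sides.

\subsection{The model}

We fix $\beta>\beta_{\rm c}$. Constants $c,C\in(0,\infty)$ depend only on $\beta$ and may change from line to line. When used as a set of sites, a product of intervals stands for its intersection with $\Z^2$. Put
\[
\Hp=\Z\times[0,\infty),\qquad \Hm=\Z^2\setminus\Hp,\qquad \sB_n=(-n,n]\times[0,n).
\]
For a finite $\Lambda\subset\Z^2$ and $\eta\in\{\pm1\}^{\Z^2}$, the measure $\mu^\eta_{\Lambda;h}$ is carried by the configurations equal to $\eta$ off $\Lambda$, and is given by
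\[
\mu^\eta_{\Lambda;h}(\sigma)=\frac1{Z^\eta_{\Lambda;h}}\exp\Bigl(\beta\sum_{\{i,j\}\cap\Lambda\ne\emptyset}\sigma_i\sigma_j+h\sum_{i\in\Lambda}\sigma_i\Bigr),
\]
where $\{i,j\}$ runs over nearest-neighbor pairs. The superscripts $+$ and $-$ denote constant boundary conditions. The superscript $\pm$ denotes the boundary condition equal to $+1$ on $\Hp$ and $-1$ on $\Hm$. For infinite $\Lambda\subset\Hp$, we define $\mu^\pm_{\Lambda;h}$ as the decreasing limit of $\mu^\pm_{\Lambda\cap\sB_n;h}$. A measure is \emph{Gibbs in $B$} if its conditional law given the spins off $B$ is $\mu^\sigma_{B;h}$.

As in \cite{IOSV}, two sites are \emph{s-adjacent} if they are nearest neighbors or differ by $\pm(1,-1)$. \emph{Clusters} are maximal s-connected sets of equal spins, and \emph{contours} are the dual paths separating them. This adjacency makes $\Z^2$ a triangular lattice. Hence a horizontal and a vertical s-crossing of a rectangle share a site, and the outer s-boundary of a finite s-connected set is s-connected.

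Suppose that $\sigma=-1$ on $\Hm$, and let $\cC$ be the cluster containing $\Hm$. Given a ceiling $Y\in\mathbb N\cup\{\infty\}$, define the envelopes
\begin{align*}
\gamma^+(x)&=1+\sup\{y<Y:(x,y)\in\cC\},\\
\gamma^-(x)&=\min\{y:(x,y)\text{ is in the cluster of }(x,\gamma^+(x))\}-1,
\end{align*}
with $\gamma^-(x)=-1$ if $\gamma^+(x)=Y$. For the $\pm$ boundary condition we always take $Y=\infty$. In a box, $\gamma^\pm$ are then the envelopes of the open contour $\gamma$ used in \cite{IOSV}.

\subsection{Scaling, Ferrari--Spohn diffusion and the main results}

Let $m$ be the spontaneous magnetization. Let $\tau$ be the surface tension, extended to a norm on $\R^2$, and put $\tau_0=\tau(1,0)$. Let $\mathbf K=\{z:z\cdot x\le\tau(x)\ \forall x\}$ be the Wulff shape, and let $\chi$ be its curvature at $(\tau_0,0)$. Set
\[
\kappa=2m\sqrt\chi,\qquad \varphi_0(r)=\mathsf{Ai}\bigl((2\kappa)^{1/3}r-\omega_1\bigr),
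\]
where $-\omega_1$ is the first zero of the Airy function. We write $X$ for the stationary Ferrari--Spohn diffusion on $(0,\infty)$ with generator $\frac12\psi''+(\varphi_0'/\varphi_0)\psi'$.

The natural scales and windows are
\[
L=h^{-2/3},\qquad H=h^{-1/3},\qquad \sV_\ell=[-\ell L,\ell L]\times[0,\ell H].
\]
We interpolate $\gamma^\pm$ linearly and set $\hat\gamma^\pm(t)=\gamma^\pm(Lt)/(H\sqrt\chi)$. Weak convergence of processes, written $\Rightarrow$, refers to the topology of uniform convergence on compact sets. We usually omit the index of a sequence.

\begin{theorem}\label{thm:main}
Let $\beta>\beta_{\rm c}$, let $h_k>0$ tend to $0$, and let $\Lambda_k\subset\Hp$ be finite or infinite. Assume that, for every $\ell$, the window $\sV_\ell$ (with $h=h_k$) is contained in $\Lambda_k$ for all large $k$. Then $(\hat\gamma^-,\hat\gamma^+)\Rightarrow(X,X)$ under $\mu^\pm_{\Lambda_k;h_k}$.
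\end{theorem}

\begin{remark}
For $\Lambda=[-N,N]\times[0,M]$ the assumption reads
\[
Nh^{2/3}\to\infty\quad\text{and}\quad Mh^{1/3}\to\infty .
\]
Both conditions are necessary, because $X$ is positive and $X(0)$ has unbounded support. The case $M=N$, $h=\lambda/N$ is the main theorem of \cite{IOSV}, after a rescaling by powers of $\lambda$. The case $\Lambda=\Hp$ is the thermodynamic limit. Proposition~\ref{prop:crit} gives the limit in the borderline case $M\asymp N\asymp h^{-2/3}$.
\end{remark}

The next theorem extends the upper tail bound of \cite{GG} to all volumes and all heights.

\begin{theorem}\label{thm:tail}
For all $\Lambda\subset\Hp$, $h\in(0,1]$, $x\in\Z$ and $w\ge0$,
\begin{equation}\label{eq:tail}
\mu^\pm_{\Lambda;h}\Bigl(\max_{|x'-x|\le 2L}\gamma^+(x')>w\Bigr)\le Ce^{-c\rho(w)},\qquad \rho(w)=\min\{w,\,w^{3/2}h^{1/2}\}.
\end{equation}
In the setting of Theorem~\ref{thm:main}, and in particular in the half-plane,
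\begin{equation}\label{eq:mean}
\mu^\pm_{\Lambda;h}\bigl(\gamma^\pm(0)\bigr)=\Bigl(\frac{2\omega_1}3+o(1)\Bigr)\Bigl(\frac{\chi}{4mh}\Bigr)^{1/3}.
\end{equation}
\end{theorem}

Now let $\sQ_N=[-N,N]\times[0,2N]$. Let $\mathbf S_\lambda$ be the union of the translates of $(2m\lambda)^{-1}\mathbf K$ contained in the real square $[-1,1]\times[0,2]$. Schonmann and Shlosman \cite{SS} identified the threshold $\lambda_{\rm c}>\tau_0/(2m)$ above which $\mu^-_{\sQ_N;\lambda/N}$ exhibits a droplet of $+$ phase, and showed that its limit shape is $\mathbf S_\lambda$. This shape touches the bottom side along $[-\alpha_\lambda,\alpha_\lambda]$, where $\alpha_\lambda=1-\tau_0/(2m\lambda)$.

In $\sQ_N$ we use the ceiling $Y=N$. Envelopes along another side are defined by first mapping that side to the bottom, using a diagonal reflection of the square or the product of the two. These maps preserve s-adjacency.

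\begin{theorem}\label{thm:SS}
Let $\beta>\beta_{\rm c}$ and $\lambda>\lambda_{\rm c}$. Let $h_N\to0$ with $h_N\ge\lambda/N$, and let $x_N\in\Z$ satisfy $\limsup|x_N|/N<\alpha_\lambda$. Under $\mu^-_{\sQ_N;h_N}$, the rescaled envelopes centered at $x_N$ converge weakly to $(X,X)$. If such a point is chosen on each side of the square, the four pairs converge jointly and their limits are independent.
\end{theorem}

\subsection{Structure of the proof}

In \cite{IOSV} the interface is coupled with an area-tilted random walk. The relation $h=\lambda/N$ serves there to exclude supercritical droplets below the interface and to control the effect of the field along it. We use neither this coupling nor the main theorem of \cite{IOSV}. Apart from \cite{SS}, which enters only in Theorem~\ref{thm:SS}, our inputs are correlation inequalities and the zero-field results listed in Section~\ref{sec:inputs}.

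\subsubsection*{Descent of the interface}
Suppose that $\cC$ stays below height $w$ along a long interval. We show that it then stays below a fixed fraction of $w$ along a slightly shorter interval, except with probability $Ce^{-c\rho(w)}$. The errors are summable over geometric scales, so the descent can start at any height and be continued down to heights of order $H$. By monotonicity, we may keep the field only on a band that is too thin to contain a supercritical droplet. The required lower bound on the partition function comes from a reflection inequality, which compares a horizontal interface with a straight slanted one.

Moving a contour step by step by monotonicity is an idea used for the SOS model in \cite{CLMST}. The comparison of a Gaussian cost with an area gain underlies \cite{V,GG}. The reflection inequality is an instance of reflection positivity \cite{FILS}.

\subsubsection*{Boxes of critical width}
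In $\sB_n$ with $n\approx\ell L$, the field changes the measure by a density that is bounded in $L^2$. The zero-field invariance principle of \cite{IOVW} then gives an area-tilted Brownian excursion, which converges to $X$ as $\ell\to\infty$.

\subsubsection*{Loss of memory}
We sample two systems independently. Somewhere on each side of a given window, the interface of one lies above that of the other, and conversely. This forces the two laws to be close in total variation inside the window. The use of two independent copies goes back to Aizenman \cite{A}, and the passage to total variation is Sheffield's cluster swapping \cite[Chapter~8]{S}. We apply this with a box of critical width as one of the two systems.

\subsection{Open problems}
Our argument gives no rate of convergence. One expects the memory of the boundary condition to decay exponentially on the scale $L$. We also do not treat the endpoints of the flat sides of $\mathbf S_\lambda$, or the remaining problems of \cite[Section~1.5]{IOSV}.

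\section{Zero-field estimates; two consequences of monotonicity}\label{sec:inputs}

\subsection{Known results}

For a rectangle $\Lambda$, let $\Lambda^*$ be the set of corners of the unit squares centered at its sites. Let $G_\Lambda(u,v)$ be the two-point function of the Ising model on $\Lambda^*$ with free boundary condition at the dual inverse temperature $\beta^*$. It increases to a limit $G(u,v)$ as $\Lambda\uparrow\Z^2$. We write $|\cdot|$ for the Euclidean norm.

\begin{enumerate}[label=(Z\arabic*),leftmargin=*,itemsep=3pt]
\item\label{Z1} \emph{Pure phases} (see \cite{CIV} and \cite[Section~2.2]{IOSV}). For all finite $\Lambda$ and all $i$, the $\mu^+_{\Lambda;0}$-probability that an s-path of $-$ spins joins $i$ to a site at distance at least $r$ is at most $Ce^{-cr}$. By FKG, this also holds for $h\ge0$, and it implies
\[
0\le\mu^+_{\Lambda;0}(\sigma_i)-m\le Ce^{-c\,{\rm dist}(i,\Lambda^c)}.
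\]

\item\label{Z2} \emph{Ornstein--Zernike asymptotics} \cite[Theorems A and B]{CIV}. Uniformly in $u$ and $v$,
\[
G(u,v)\asymp(1+|v-u|)^{-1/2}e^{-\tau(v-u)}.
\]
The norm $\tau$ has the lattice symmetries, is analytic away from $0$, and satisfies
\[
\tau(z)+\tau(z')-\tau(z+z')\ge c\bigl(|z|+|z'|-|z+z'|\bigr).
\]
In particular, $\tau(x,y)\le\tau_0x+Cy^2/x$ for $|y|\le x$.

\item\label{Z3} \emph{Random lines} \cite[Section~6]{PV}. There are weights $q_\Lambda(\gamma)\ge0$ on open contours in $\Lambda^*$, which decrease as $\Lambda$ increases, such that
\[
\sum_{\gamma:u\to v}q_\Lambda(\gamma)=G_\Lambda(u,v),\qquad \sum_{\gamma:u\to v,\ \gamma\ni t}q_\Lambda(\gamma)\le G(u,t)G(t,v).
\]
If $\eta$ changes sign along the boundary of $\Lambda$ exactly at $u$ and $v$, then $Z^\eta_{\Lambda;0}/Z^+_{\Lambda;0}=G_\Lambda(u,v)$, and the open contour has law $q_\Lambda(\cdot)/G_\Lambda(u,v)$.

\item\label{Z4} \emph{Gaussian tail} \cite[Proposition~4.4]{LMST}. If $R\subset\Hp$ is a rectangle of width $n$ resting on the wall and $0\le w\le n$, then
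\[
\mu^\pm_{R;0}(\cC\text{ reaches height }w)\le Ce^{-cw^2/n}.
\]
By FKG, this also holds for $h\ge0$.

\item\label{Z5} \emph{Invariance principle} \cite[Theorem~1.1]{IOVW}. Under $\mu^\pm_{\sB_n;0}$, the two processes $(\chi n)^{-1/2}\gamma^\pm(nt)$, $t\in[-1,1]$, converge jointly to one and the same Brownian excursion of duration $2$.\footnote{The theorem is stated in \cite{IOVW} for a random-cluster component that contains $\gamma$. We use the normalization of \cite{IOSV}, in which $\chi$ is the variance of the interface per unit of horizontal length; the arXiv version of \cite{IOVW} does not display the factor $\sqrt2$ coming from the width $2n$. No step below depends on the value of this constant.}
\end{enumerate}

We also use the Markov property of the open contour. Given $\gamma$, the spins bordering it are frozen. The remaining spins have $+$ boundary condition above $\gamma$ and $-$ boundary condition below it, independently.

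\subsection{Exploring clusters}

For $R\subset\Z^2$, an \emph{$R$-cluster} is a maximal s-connected set of $-$ spins of $\sigma|_R$. The following lemma records a standard exploration argument.

\begin{lemma}\label{lem:explore}
Let $\Lambda,R$ be finite, let $U,F,F'\subset R$, and suppose that $\eta=+1$ on $R\setminus\Lambda$. Let $\xi$ equal $+1$ on $U$ and $-1$ off $R$. Then
\[
\mu^\eta_{\Lambda;h}(\text{an $R$-cluster meets $F$ and $F'$ but not $U$})\le\mu^\xi_{R\setminus U;h}(\text{an $R$-cluster meets $F$ and $F'$}).
\]
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the union of the $R$-clusters meeting $U$. Obtain $D$ from $R\cap\Lambda$ by removing $U$, $\mathcal E$ and the s-neighbors of $\mathcal E$. Every $R$-cluster missing $U$ lies in $D$. Each value of $\mathcal E$ is determined by spins outside the corresponding set $D$.

Given $\mathcal E$ and the spins off $D$, the law in $D$ is therefore a Gibbs measure. Its boundary spins are $+1$ at all sites of $R\setminus D$ adjacent to $D$. By FKG, it dominates $\mu^\xi_{R\setminus U;h}$ conditioned on $\sigma=+1$ on $R\setminus D$, and hence it dominates $\mu^\xi_{R\setminus U;h}$ restricted to $D$. The claim follows, since the existence of an s-path of $-$ spins in $D$ from $F$ to $F'$ is a decreasing event.
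\end{proof}

\subsection{A field on a thin band}

Write $S_W=\sum_{i\in W}\sigma_i$. The next proof adapts a comparison made for contours in \cite[Section~3.2]{IOSV}.

\begin{lemma}\label{lem:band}
There is $\delta=\delta(\beta)>0$ with the following property. If $\Lambda$ is finite, $W\subset\Lambda$ is contained in $w$ rows, and $|g|w\le\delta$, then
\[
\bigl|\log\mu^+_{\Lambda;0}(e^{gS_W})-g\,\mu^+_{\Lambda;0}(S_W)\bigr|\le Cg^2|W|.
\]
By symmetry, the same holds for $\mu^-_{\Lambda;0}$.
\end{lemma}

\begin{proof}
Let $\mu_s$ be the measure with $+$ boundary condition and field $s$ on $W$ only, where $|s|\le|g|$. The derivative of $\log\mu_0(e^{sS_W})$ is $\mu_s(S_W)$. It thus suffices to prove $|\mu_s(\sigma_i)-\mu_0(\sigma_i)|\le C|s|$.

Let $M$ be the nearest-neighbor component of $-$ spins containing $i$, which is empty if $\sigma_i=+1$. For a connected set $P\ni i$ with exterior nearest-neighbor boundary $\partial P$,
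\[
\mu_s(M=P)=\mu_s(\sigma=+1\text{ on }\partial P)\;\mu_s(\sigma=-1\text{ on }P\mid\sigma=+1\text{ on }\partial P).
\]
The first factor increases with $s$. The second differs from its value at $s=0$ by a factor between $e^{-2|s||P\cap W|}$ and $e^{2|s||P\cap W|}$. Summing over $P$ and using FKG for the opposite bounds, we get
\begin{align*}
0\le\mu_s(\sigma_i=-1)-\mu_0(\sigma_i=-1)&\le\mu_0\bigl(e^{2|s||M\cap W|}-1\bigr)&&\text{if }s\le0,\\
0\le\mu_0(\sigma_i=-1)-\mu_s(\sigma_i=-1)&\le\mu_0\bigl(1-e^{-2s|M\cap W|}\bigr)&&\text{if }s\ge0.
\end{align*}
Let $r$ be the side of the smallest square containing $M$. Then $|M\cap W|\le\min\{r^2,rw\}$, so both right-hand sides are at most $2|s|\,\mu_0(r^2e^{2\delta r})$. By \ref{Z1}, this is at most $C|s|$ when $\delta$ is small.
\end{proof}

\section{Descent of the interface}\label{sec:descent}

\subsection{A slanted interface}

Let $w,n$ be positive integers with $w\le n/4$. In this subsection and the next, put
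\[
I=[-n,n],\qquad R=I\times[-w,w],\qquad b=-\lfloor w/2\rfloor .
\]
For $a,a'\in\{0,b\}$, let $\eta^{a,a'}_i=+1$ if $i_1\le0$ and $i_2\ge a$, or if $i_1>0$ and $i_2\ge a'$. Let $\eta^{a,a'}_i=-1$ otherwise. Write $\mu^{a,a'}$ for the zero-field measure in $R$ with this boundary condition. Under $\mu^{0,b}$, the open contour joins $u=(-n-\frac12,-\frac12)$ to $v=(n+\frac12,b-\frac12)$. Note that $w$ and $n$ are large whenever $w^2/n$ is large.

\begin{lemma}\label{lem:slant}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $w^2/n$ is large enough, then $G_R(u,v)\ge cn^{-1/2}e^{-\tau(v-u)}$.
\item Let $\eps\in(0,1)$. If $w^2/n$ is large enough in terms of $\eps$, then $\mu^{0,b}(\sigma_i)\ge m-\eps$ for every $i\in R$ with $|i_1|\le(1-\eps)n$ and $i_2\ge-\eps w/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We first prove the bound in the square $\Delta=[-n,n]^2$. Let $k$ be a large constant, and put $u'=u+(k,0)$ and $v'=v-(k,0)$. Let $e$ be the unit vector along $v'-u'$; its slope is at most $1/8$ in absolute value.

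The dual vertices $t$ for which both $t-u'$ and $v'-t$ make an angle at most $\pi/8$ with $e$ belong to $\Delta^*$. Consider $t\notin\Delta^*$, and suppose that $t-u'$ makes a larger angle. Then $|t-u'|\ge k$, and
\[
|t-u'|+|v'-t|-|v'-u'|\ge|t-u'|-(t-u')\cdot e\ge c|t-u'| .
\]
Since $1+|v'-u'|\le(1+|t-u'|)(1+|v'-t|)$, it follows from \ref{Z2} that
\[
G(u',t)G(t,v')\le Ce^{-c|t-u'|}G(u',v').
\]
The case of $v'-t$ is symmetric. We can therefore fix $k=k(\beta)$ so that $\sum_{t\notin\Delta^*}G(u',t)G(t,v')\le\frac12G(u',v')$. By \ref{Z3}, for any rectangle $\Lambda\supset\Delta$,
\[
G_\Delta(u',v')\ge\sum_{\gamma:u'\to v',\ \gamma\subset\Delta^*}q_\Lambda(\gamma)\ge G_\Lambda(u',v')-\tfrac12G(u',v').
\]
Let $\Lambda\uparrow\Z^2$. The GKS inequality and \ref{Z2} then give
\[
G_\Delta(u,v)\ge(\tanh\beta^*)^{2k}G_\Delta(u',v')\ge cn^{-1/2}e^{-\tau(v-u)} .
\]

By \ref{Z3} again, $G_R(u,v)\ge G_\Delta(u,v)\,\mu^{\eta^{0,b}}_{\Delta;0}(\gamma\subset R^*)$. If $\gamma$ leaves $R^*$ through the top, an s-path of $-$ spins in $I\times[0,n]$ joins row $0$ to row $w$. Conditioning on the spins in $\Hm$ and using FKG and \ref{Z4}, we bound the probability of this by $Ce^{-cw^2/n}$. If $\gamma$ leaves through the bottom, an s-path of $+$ spins in $I\times[-n,b-1]$ joins row $b-1$ to row $-w-1$. The same bound applies after a rotation by $\pi$ and a spin flip. Hence $\gamma\subset R^*$ with probability at least $1/2$.

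(b) If $i$ is not above $\gamma$, then $\gamma$ visits a dual vertex $t$ with $t_1=i_1+\frac12$ and $t_2>i_2$. At abscissa $t_1$, the segment $[u,v]$ has height at most $-\eps w/4$. So $t$ lies above this segment at a vertical distance $s\in[\eps w/10,3w]$. Thus
\[
|t-u|+|v-t|-|v-u|\ge cs^2/n,\qquad |t-u|\ge\eps n,\qquad|v-t|\ge\eps n .
\]
By \ref{Z2}, \ref{Z3} and (a), the probability that $i$ is not above $\gamma$ is at most
\[
\frac{C}{\eps\sqrt n}\sum_se^{-cs^2/n}\le\frac C\eps\,e^{-c\eps^2w^2/n}\le\frac\eps2 .
\]
When $i$ is above $\gamma$, the conditional mean of $\sigma_i$ is at least $m$.
\end{proof}

\subsection{The field pulls the interface down}

The rectangle $I\times[-w,-1]$ with the $\pm$ boundary condition has $+$ spins above it and $-$ spins on its other three sides. Let $\nu$ be its Gibbs measure with field $h$.

\begin{lemma}\label{lem:pull}
There are $\theta\in(0,1/10)$ and $A\ge4$, depending only on $\beta$, with the following property. Let $h>0$, $n\ge A(w+\sqrt{w/h})$ and $d=\lfloor\theta w\rfloor$. Let $E$ be the event that an s-path of $-$ spins crosses $I\times[-d,-1]$ from left to right. Then $\nu(E)\le Ce^{-w^2/n}$.
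\end{lemma}

\begin{proof}
Put
\[
\eps=\frac m{40},\qquad\theta=\frac\eps{20},\qquad W=I\times[-2d,-d-1],\qquad g=\frac{A_0w}{n^2},
\]
where $A_0=A_0(\beta)$ is chosen at the end. Take $A$ so large that $A^2\ge A_0$ and $A_0/A^2\le\delta$. Then $g\le h$ and $gw\le\delta$. We may assume that $w^2/n$ is as large as needed, since otherwise the claim holds by the choice of $C$. In particular, $w$ is large and $g$ is small.

We lower the field to $g$ on $W$ and to $0$ elsewhere, and we free the spins of $R\cap\Hp$. Both changes make the decreasing event $E$ more likely, so
\begin{equation}\label{eq:ratio}
\nu(E)\le\frac{\mu^{0,0}(e^{gS_W}\mathbf 1_E)}{\mu^{0,0}(e^{gS_W})}.
\end{equation}

\emph{The numerator.} On $E$, condition on the highest crossing. The region below it contains $W$ and has $-$ boundary condition. By FKG, Lemma~\ref{lem:band} and \ref{Z1}, the numerator is at most
\[
\mu^-_{R;0}(e^{gS_W})\le e^{g|W|(-m+Cg)}\le1 .
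\]

\emph{The denominator.} Let $Z_g(a,a')$ be the partition function in $R$ with boundary condition $\eta^{a,a'}$ and field $g$ on $W$ only. Condition on the spins $\zeta$ of the middle column. Since $R$ and $W$ are symmetric about that column,
\[
Z_g(a,a')=\sum_\zeta p(\zeta)\,\psi_a(\zeta)\,\psi_{a'}(\zeta),
\]
where $p>0$ and $\psi_a$ is the partition function of the left half. The Cauchy--Schwarz inequality gives $Z_g(0,b)^2\le Z_g(0,0)Z_g(b,b)$. Equivalently,
\begin{equation}\label{eq:RP}
\mu^{0,0}(e^{gS_W})\ge\frac{Z_0(0,b)^2}{Z_0(0,0)Z_0(b,b)}\cdot\frac{\mu^{0,b}(e^{gS_W})^2}{\mu^{b,b}(e^{gS_W})}.
\end{equation}

Divide each $Z_0$ by $Z^+_{R;0}$ and apply \ref{Z2}, \ref{Z3} and Lemma~\ref{lem:slant}(a). The factors $n^{-1/2}$ cancel, so the first fraction in \eqref{eq:RP} is at least
\[
c\,e^{-2\tau(v-u)+2\tau_0(2n+1)}\ge c\,e^{-C_1w^2/n}.
\]
Here $C_1$ depends on $\beta$ but not on $A_0$.

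Lemma~\ref{lem:slant}(b) applies to all sites of $W$ except a fraction at most $2\eps$. Hence $\mu^{0,b}(S_W)\ge(m-5\eps)|W|=\frac78m|W|$, and Jensen's inequality gives
\[
\mu^{0,b}(e^{gS_W})\ge e^{\frac78mg|W|}.
\]
By \ref{Z1}, $\mu^+_{R;0}(S_W)\le m|W|+Cd+C|W|e^{-cw}$. Thus FKG and Lemma~\ref{lem:band} give
\[
\mu^{b,b}(e^{gS_W})\le\mu^+_{R;0}(e^{gS_W})\le e^{\frac98mg|W|}.
\]
Finally, $|W|\ge\theta nw$, so $g|W|\ge A_0\theta w^2/n$. The denominator in \eqref{eq:ratio} is therefore at least
\[
c\exp\Bigl[\bigl(\tfrac58m\theta A_0-C_1\bigr)\frac{w^2}n\Bigr].
\]
We conclude by taking $A_0=8(C_1+1)/(5m\theta)$.
\end{proof}

\subsection{One step of the descent}

In the rest of this section, $\mu=\mu^\eta_{\Lambda;h}$, where $\Lambda\subset\Hp$ is finite and $\eta=-1$ on $\Hm$.

\begin{lemma}\label{lem:step}
Let $x\in\Z$ and $n\ge A(w+\sqrt{w/h})$. Put
\[
R=[x-3n-1,x+3n+1]\times[0,w],\qquad F=[x-n,x+n]\times[(1-\tfrac\theta4)w,w],
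\]
and let $U$ be the top row of $R$. If $\eta=+1$ on $R\setminus\Lambda$, then
\[
\mu(\cC\cap F\ne\emptyset,\ \cC\cap U=\emptyset)\le Ce^{-cw^2/n}.
\]
\end{lemma}

\begin{proof}
Again we may assume that $w$ is large. Let $F'$ be the union of the bottom row and the two extreme columns of $R$. On the event in question, follow an s-path of $-$ spins from $F$ to $\Hm$ until it leaves $R$. This shows that an $R$-cluster meets $F$ and $F'$ but not $U$. By Lemma~\ref{lem:explore}, it suffices to bound the probability that an $R$-cluster meets $F$ and $F'$ under the measure $\nu'$ in $R\setminus U$ with $+$ spins on $U$ and $-$ spins off $R$.

Let $J_-=[x-3n-1,x-n-1]$ and $J_+=[x+n+1,x+3n+1]$. On each rectangle $J_\pm\times[0,w-1]$, the measure $\nu'$ dominates a translate of $\nu$. By Lemma~\ref{lem:pull}, except with probability $Ce^{-w^2/n}$, neither $J_-\times[w-d,w-1]$ nor $J_+\times[w-d,w-1]$ is crossed from left to right by an s-path of $-$ spins. Assume that this is the case.

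Let $R'$ consist of the top $d+1$ rows of $R$. Let $U'$ be the union of $U$ and the two extreme columns of $R'$. By our assumption, no $R'$-cluster meets both $F$ and $U'$. If an $R$-cluster meets $F$ and $F'$, then some $R'$-cluster must therefore meet $F$ and the bottom row of $R'$, but not $U'$.

Apply Lemma~\ref{lem:explore} again, now to $\nu'$, $R'$ and $U'$. The resulting measure lives in a rectangle of width $6n+1$, with $-$ spins below and $+$ spins on the other sides. The set $F$ lies at least $d-\theta w/4\ge\theta w/2$ rows above its bottom. So \ref{Z4} gives the bound $Ce^{-cw^2/n}$.
\end{proof}

\subsection{Iteration}

Fix $x\in\Z$ and a ceiling $Y$, and define
\[
\cA(a,w)=\bigl\{\cC\cap([x-a,x+a]\times[w,Y))\ne\emptyset\bigr\}.
\]
For integer $w<Y$, this is the event that $\gamma^+(x')>w$ for some integer $x'$ with $|x'-x|\le a$.

\begin{proposition}\label{prop:descent}
There is $A'=A'(\beta)$ with the following property. Let $h\in(0,1]$, let $w,w_*$ be integers with $H\le w\le w_*<Y$, and put $a_*=A'(w_*+\sqrt{w_*/h})$. If $\eta=+1$ on $([x-a_*,x+a_*]\times[0,w_*])\setminus\Lambda$, then
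\[
\mu(\cA(2L,w))\le Ce^{-c\rho(w)}+\mu(\cA(a_*,w_*)).
\]
\end{proposition}

\begin{proof}
We may assume that $\rho(w)$ is large, and then so is $w$. Set $w_0=w$ and
\[
w_{k+1}=\min\{\lfloor(1+\theta/4)w_k\rfloor,\,w_*\},
\]
stopping at the first index $j$ with $w_j=w_*$. Then $(1-\theta/4)w_{k+1}\le w_k$. Also $w_{k+1}\ge(1+\theta/8)w_k$, except possibly at the last step. Define
\[
n_k=\bigl\lceil A(w_k+\sqrt{w_k/h})\bigr\rceil,\qquad a_0=\lceil2L\rceil,\qquad a_{k+1}=a_k+4n_{k+1}.
\]
Since $w\ge H$, we have $n_0\ge AL$. The geometric growth of $w_k$ then gives $a_k\le Cn_k$. We choose $A'$ so that $a_j\le a_*$.

On $\cA(a_k,w_k)\setminus\cA(a_{k+1},w_{k+1})$, the cluster $\cC$ meets $[x-a_k,x+a_k]\times[w_k,w_{k+1}]$ and misses $[x-a_{k+1},x+a_{k+1}]\times\{w_{k+1}\}$. Cover $[x-a_k,x+a_k]$ by at most $C$ intervals of half-length $n_{k+1}$ with integer centers in it. Applying Lemma~\ref{lem:step} to each of them, we obtain
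\[
\mu\bigl(\cA(a_k,w_k)\setminus\cA(a_{k+1},w_{k+1})\bigr)\le Ce^{-cw_{k+1}^2/n_{k+1}}\le Ce^{-c\rho(w_{k+1})}.
\]
Since $\rho(w_{k+1})\ge(1+\theta/8)^k\rho(w)$, the sum over $k<j$ is at most $Ce^{-c\rho(w)}$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:tail}]
The bound is trivial for $w\le2H$, and we may assume that $w$ is an integer. If $\Lambda$ is finite, take $w_*\ge w$ above $\Lambda$ in Proposition~\ref{prop:descent}. Then $\cA(a_*,w_*)$ cannot occur. The bound passes to infinite $\Lambda$ by weak convergence, because $\cA(2L,w)$ is an increasing union of local events.
\end{proof}

\section{Boxes of critical width}

Let $\mathbf P_\ell$ be the law of the Brownian excursion $\mathfrak e$ on $[-\ell,\ell]$, reweighted by $\exp(-\kappa\int\mathfrak e)$ and extended by $0$ outside that interval. We call a site \emph{long} if its cluster contains a site at sup-distance at least $H$ from it. This property depends only on the spins within sup-distance $H+1$. In a box, we call a configuration \emph{clean} if it has no long $-$ site above $\gamma$ and no long $+$ site below $\gamma$.

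\begin{proposition}\label{prop:crit}
Let $h\to0$ and $n/L\to\ell\in(0,\infty)$. Under $\mu^\pm_{\sB_n;h}$, we have $(\hat\gamma^-,\hat\gamma^+)\Rightarrow(\mathfrak e,\mathfrak e)$, where $\mathfrak e$ has law $\mathbf P_\ell$. Moreover, the configuration is clean with probability tending to one.
\end{proposition}

\begin{proof}
Write $\mu_0=\mu^\pm_{\sB_n;0}$ and $\Psi=\exp(h(S_{\sB_n}-m|\sB_n|))$. The density of $\mu^\pm_{\sB_n;h}$ with respect to $\mu_0$ is $\Psi/\mu_0(\Psi)$. Since $hn\to0$, Lemma~\ref{lem:band} applies to every subset of $\sB_n$. Together with FKG and \ref{Z1}, it gives
\begin{equation}\label{eq:L2}
\mu_0(\Psi^2)\le\mu^+_{\sB_n;0}(\Psi^2)\le e^{Chn+Ch^2n^2}\to1 .
\end{equation}
Applying the same lemma above and below $\gamma$, we get
\[
\log\mu_0(\Psi\mid\gamma)=h\sum_{i\in\sB_n}\bigl(\mu_0(\sigma_i\mid\gamma)-m\bigr)+O(h^2n^2).
\]

Let $r=(\log n)^2$, and consider a site $i$ at distance more than $r$ from both $\gamma$ and $\sB_n^c$. By \ref{Z1}, its summand is $O(e^{-cr})$ if $i$ is above $\gamma$, and $-2m+O(e^{-cr})$ if $i$ is below $\gamma$. By \ref{Z5}, both envelopes are uniformly close on the scale $\sqrt n$ to one continuous function. Hence the remaining sites, together with those between the envelopes, number $o(n^{3/2})$ in probability. As $h\asymp n^{-3/2}$, it follows that, in $\mu_0$-probability,
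\[
\log\mu_0(\Psi\mid\gamma)=-2mh\sum_x\gamma^+(x)+o(1)=-\kappa\int\hat\gamma^+(t)\,dt+o(1).
\]

By \eqref{eq:L2}, the variables $\mu_0(\Psi\mid\gamma)$ are uniformly integrable. Thus \ref{Z5} and Brownian scaling give the asserted convergence, and show that $\mu_0(\Psi)$ has a positive limit.

Conditioning on $\gamma$ and using \ref{Z1}, we see that the configuration fails to be clean with $\mu_0$-probability at most $Cn^2e^{-cH}\to0$. The Cauchy--Schwarz inequality and \eqref{eq:L2} transfer this conclusion to $\mu^\pm_{\sB_n;h}$.
\end{proof}

For $K\ge1$, put $n=\lfloor L/2\rfloor$ and $P_K=(-n,n]\times[0,2KH]$. A \emph{bump} in a horizontal translate of $P_K$ is an s-path of $-$ spins inside it that joins row $0$ to row $\lceil KH\rceil$.

\begin{lemma}\label{lem:bump}
For every $K\ge1$ there is $p_K>0$ such that, for all small $h$ and all $\eta$ equal to $-1$ on $\Hm$,
\[
\mu^\eta_{P_K;h}(\text{there is a bump})\ge p_K .
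\]
\end{lemma}

\begin{proof}
By FKG, it suffices to treat the $\pm$ boundary condition. The maximum of a Brownian excursion has full support in $(0,\infty)$. By Proposition~\ref{prop:crit}, the event $\max\gamma^+\in(\frac54KH,\frac74KH)$ therefore has $\mu^\pm_{\sB_n;h}$-probability at least some $p_K>0$ for all small $h$.

Let $R=[-n,n+1]\times[0,2KH+1]$ and $U=R\setminus P_K$. On the above event, an $R$-cluster meets rows $0$ and $\lceil KH\rceil$ but not $U$. Lemma~\ref{lem:explore} now gives the claim.
\end{proof}

\section{Loss of memory}

\begin{definition}
Consider a sequence of measures $\mu$, fields $h\to0$ and ceilings $Y$, with $Y/H\to\infty$ and $\sigma=-1$ on $\Hm$ almost surely. We call the sequence \emph{regular} if the following conditions hold.
\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item\label{R1} For every $\ell$, the measure $\mu$ is eventually Gibbs in $\sV_\ell$ with field $h$.
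\item\label{R2} There are numbers $\eps_K$, tending to $0$ as $K\to\infty$, such that for all $t\in\R$ and $K\ge2$,
\[
\limsup\mu\Bigl(\max_{|x-tL|\le L}\gamma^+(x)>KH\Bigr)\le\eps_K .
\]
\item\label{R3} For every $\ell$, with probability tending to one, all long $-$ sites of $\sV_\ell$ belong to $\cC$.
\end{enumerate}
\end{definition}

Given two measures $\mu$ and $\mu'$, let $(\sigma,\sigma')$ have law $\mathbb P=\mu\otimes\mu'$. For finite sets $V\subset B$, let $\cD(V,B)$ be the event that some nearest-neighbor path from $V$ to $B^c$ has $\sigma=-1$ and $\sigma'=+1$ at all its sites. Define $\cD'(V,B)$ by exchanging $\sigma$ and $\sigma'$. Write $\|\mu-\mu'\|_V$ for the total variation distance between the marginals on $V$.

The next lemma is the Ising case of cluster swapping \cite[Chapter~8]{S}. We include its proof.

\begin{lemma}\label{lem:swap}
If $\mu$ and $\mu'$ are Gibbs in $B$ with the same field, then
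\[
\|\mu-\mu'\|_V\le\mathbb P(\cD(V,B))+\mathbb P(\cD'(V,B)).
\]
\end{lemma}

\begin{proof}
Put $s=(\sigma+\sigma')/2$ and $t=(\sigma'-\sigma)/2$. Condition on $s$ and on both configurations off $B$. We have
\[
\sigma_i\sigma_j+\sigma'_i\sigma'_j=2s_is_j+2t_it_j,
\]
and the field term depends only on $s$. Hence $t$ is a zero-field Ising model at inverse temperature $2\beta$ on $B\cap\{s=0\}$, with the given boundary values.

Independently open each edge meeting $B$ with $t_it_j=1$, with probability $1-e^{-4\beta}$. By the Edwards--Sokal coupling, given the open edges, the components that avoid $B^c$ carry independent symmetric signs. If no component joins $V$ to $B^c$, then $\sigma=s-t$ and $\sigma'=s+t$ have the same conditional law on $V$. Otherwise $\cD(V,B)$ or $\cD'(V,B)$ occurs, since $t$ is constant and nonzero on such a component.
\end{proof}

\begin{proposition}\label{prop:memory}
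Let $\mu$ and $\mu'$ be regular sequences with the same fields. For every $T\ge1$,
\begin{equation}\label{eq:block}
\lim_{\ell\to\infty}\limsup\mathbb P\bigl(\cD(\sV_T,\sV_\ell)\bigr)=0,
\end{equation}
and likewise for $\cD'$. Consequently, $\|\mu-\mu'\|_{\sV_T}\to0$.
\end{proposition}

\begin{proof}
Fix integers $K,k\ge2$, put $T'=T+k+1$, and let $\ell\ge T'+2K$. Place $k$ disjoint horizontal translates of $P_K$ over $(TL,T'L]$, and $k$ more over $[-T'L,-TL)$. They all lie in $\sV_\ell$. Consider the following three events.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item On each side, one of these rectangles contains a bump of $\sigma'$. Denote the innermost such rectangles by $P^-$ and $P^+$.
\item We have $\gamma^+(\sigma)\le KH$ on the columns of $P^-$ and $P^+$.
\item We have $\gamma^+(\sigma)\le(\ell-1)H$ on $[-T'L,T'L]$, and all long $-$ sites of $\sigma$ in $\sV_T$ belong to $\cC(\sigma)$.
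\end{enumerate}
By \ref{R1} and Lemma~\ref{lem:bump}, applied successively to the rectangles, (i) fails with probability at most $2(1-p_K)^k$. The rectangles $P^\pm$ depend only on $\sigma'$, which is independent of $\sigma$. So by \ref{R2}, the probability that (i) holds and (ii) fails is at most $2\eps_K+o(1)$. By \ref{R2} and \ref{R3}, (iii) fails with probability at most $(T'+1)\eps_{\ell-1}+o(1)$.

Suppose that all three events occur and that a path $\pi$ realizes $\cD(\sV_T,\sV_\ell)$. The path lies in $\Hp$, because $\sigma'=+1$ on it. Its first site is long for $\sigma$, so $\pi\subset\cC(\sigma)$ by (iii). Again by (iii), $\pi$ stays below height $(\ell-1)H$ until it leaves the columns $[-T'L,T'L]$. It must leave these columns in order to reach $\sV_\ell^c$. It therefore crosses the columns of $P^-$ or of $P^+$, and by (ii) it does so below height $KH$. This crossing shares a site with the bump, which is impossible since $\sigma'=-1$ on the bump. Hence
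\[
\limsup\mathbb P\bigl(\cD(\sV_T,\sV_\ell)\bigr)\le2(1-p_K)^k+2\eps_K+(T'+1)\eps_{\ell-1}.
\]
Letting $\ell\to\infty$, then $k\to\infty$, and then $K\to\infty$ proves \eqref{eq:block}. The statement for $\cD'$ follows by symmetry, and the last assertion follows from Lemma~\ref{lem:swap}.
\end{proof}

\section{Proof of the main results}

\subsection{Regularity}

\begin{lemma}\label{lem:reg}
The sequences in Theorem~\ref{thm:main} are regular. So are those in Theorem~\ref{thm:SS}, after translation by $-x_N$.
\end{lemma}

\begin{proof}
Condition \ref{R1} and the condition $Y/H\to\infty$ are immediate. For Theorem~\ref{thm:SS}, they follow from $H\le L\le(N/\lambda)^{2/3}$.

We next check \ref{R3}. In finite volume, in both settings, all $-$ spins of the boundary condition belong to $\cC$. Given $\cC$, its s-neighbors are $+1$, and the remaining spins have $+$ boundary condition. By \ref{Z1}, a given site is a long $-$ site outside $\cC$ with probability at most $Ce^{-cH}$.

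For infinite $\Lambda$, couple the approximating configurations so that $\sigma^{(n)}\downarrow\sigma$. A site that is a long $-$ site outside $\cC$ for $\sigma$ has the same property for $\sigma^{(n)}$ for all large $n$. Fatou's lemma thus gives the same bound. Since $|\sV_\ell|e^{-cH}\to0$, condition \ref{R3} follows.

For Theorem~\ref{thm:main}, condition \ref{R2} follows from \eqref{eq:tail}. For Theorem~\ref{thm:SS}, we use the shape theorem of \cite{SS} in the following form.
\begin{quote}
If $\lambda>\lambda_{\rm c}$ and $F$ is a compact subset of the interior of $\mathbf S_\lambda$, then with $\mu^-_{\sQ_N;\lambda/N}$-probability tending to one, an external contour surrounds $NF$.
\end{quote}
The spins bordering that contour from inside are $+1$. Applying the statement to a slightly larger compact set and using \ref{Z1}, we obtain
\begin{equation}\label{eq:SS}
\mu^-_{\sQ_N;h}(\cC\cap NF\ne\emptyset)\to0
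\end{equation}
for $h=\lambda/N$, whichever rule is used to split contours. The event is decreasing, so \eqref{eq:SS} also holds for $h=h_N\ge\lambda/N$.

Choose $\alpha<\alpha'<\alpha_\lambda$ with $|x_N|\le\alpha N$ for all large $N$. Then choose $\eps\in(0,1)$ with $A'(\eps+\sqrt{\eps/\lambda})<\alpha'-\alpha$. Apply Proposition~\ref{prop:descent} with
\[
x=x_N+\lfloor tL\rfloor,\qquad w=\lfloor KH\rfloor,\qquad w_*=\lfloor\eps N\rfloor .
\]
Since $h\ge\lambda/N$, we have $a_*\le A'(\eps+\sqrt{\eps/\lambda})N$. For large $N$, the interval $[x-a_*,x+a_*]$ is thus contained in $[-\alpha'N,\alpha'N]$. In particular, the rectangle in the hypothesis of the proposition lies in $\sQ_N$.

The event $\cA(a_*,w_*)$ implies that $\cC$ meets $NF$, where $F=[-\alpha',\alpha']\times[\eps/2,1]\subset\R^2$. This set lies in the interior of $\mathbf S_\lambda$. Hence \eqref{eq:SS} gives \ref{R2}, with $\eps_K=Ce^{-cK^{3/2}}$.
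\end{proof}

\subsection{Convergence of the envelopes}

\begin{proposition}\label{prop:conv}
For every regular sequence, $(\hat\gamma^-,\hat\gamma^+)\Rightarrow(X,X)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:crit}, Lemma~\ref{lem:FS} and a diagonal argument, we can choose $n=n(h)$ with $n/L\to\infty$ so slowly that the following holds under $\mu'=\mu^\pm_{\sB_n;h}$: the envelopes converge to $(X,X)$, and the configuration is clean with probability tending to one. The sequence $\mu'$ is regular by Lemma~\ref{lem:reg}.

Proposition~\ref{prop:memory} compares only the spins in a window, so we need local versions of the envelopes. Fix $T\ge1$ and $K\ge2$. For $|x|\le TL+1$, define
\begin{align*}
g^+(x)&=\max\{y\le KH:(x,y)\text{ is a long $-$ site}\}+1,\\
g^-(x)&=\min\{y\le KH:(x,y)\text{ is a long $+$ site}\}-1,
\end{align*}
with $g^-(x)=-1$ if there is no such site. These functions depend only on the spins in $V=\sV_{T+K+3}$. Let $\mathcal G$ be the event that $\gamma^+(x)\le KH$ for all $|x|\le TL+1$. We claim that on $\mathcal G$, for small $h$,
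\begin{equation}\label{eq:sandwich}
g^-\le\gamma^-<\gamma^+\le g^+ .
\end{equation}

The last inequality holds because every site of $\cC$ is long. The middle one follows from the definitions. For the first, it suffices to show that all sites in the $+$ cluster of $z=(x,\gamma^+(x))$ are long. If one is not, that cluster has sup-diameter less than $2H$. Its outer s-boundary is an s-connected set of $-$ spins. This boundary contains the site of $\cC$ just below $z$, and is therefore contained in $\cC$. It also contains a site of column $x$ above $z$, at height at most $(K+2)H+1<Y$. This contradicts the definition of $\gamma^+(x)$, and proves \eqref{eq:sandwich}.

For a clean configuration in $\sB_n$ that satisfies $\mathcal G$, we also have the reverse inequalities $g^+\le\gamma^+$ and $g^-\ge\gamma^-$. Thus $g^\pm=\gamma^\pm$ for such a configuration.

By Proposition~\ref{prop:memory}, we can couple $\sigma\sim\mu$ and $\sigma'\sim\mu'$ so that they agree on $V$ with probability tending to one. Take $\eps_K$ valid for both sequences. Except with probability $2(T+2)\eps_K+o(1)$, both configurations satisfy $\mathcal G$, they agree on $V$, and $\sigma'$ is clean. In that case,
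\begin{equation}\label{eq:final}
\gamma^-(\sigma')=g^-(\sigma)\le\gamma^-(\sigma)<\gamma^+(\sigma)\le g^+(\sigma)=\gamma^+(\sigma')\quad\text{on }[-TL,TL].
\end{equation}
After rescaling, the two outer functions converge jointly to the same process $X$. Letting $K\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and of \eqref{eq:mean}]
Theorem~\ref{thm:main} follows from Lemma~\ref{lem:reg} and Proposition~\ref{prop:conv}. Since $-1\le\gamma^-<\gamma^+$, the bound \eqref{eq:tail} shows that the variables $\hat\gamma^\pm(0)$ are uniformly integrable. Their means therefore converge to $\mathbb EX(0)=\frac23\omega_1(2\kappa)^{-1/3}$, which is computed in Appendix~\ref{app}. Multiplying by $H\sqrt\chi$ gives \eqref{eq:mean}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SS}]
Convergence along each side follows from Lemma~\ref{lem:reg} and Proposition~\ref{prop:conv}. It remains to prove independence.

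For $j=1,\dots,4$, let $V_j\subset B_j$ be the copies of $\sV_T\subset\sV_\ell$ attached to the four chosen points. The sets $B_j$ are at mutual distances of order $N$. Take four independent samples of $\mu=\mu^-_{\sQ_N;h_N}$. Build a configuration $\sigma'$ that equals the $j$-th sample on $B_j$ and its nearest neighbors, and equals $-1$ elsewhere. Its law is Gibbs in $\bigcup_jB_j$.

The event $\cD(\bigcup_jV_j,\bigcup_jB_j)$ is the union of the events $\cD(V_j,B_j)$. Each of these has the same probability as for two independent copies of $\mu$, so \eqref{eq:block} applies to it. The same holds for $\cD'$. By Lemma~\ref{lem:swap}, the joint law of the four restrictions $\sigma|_{V_j}$ approaches the product of its marginals in total variation, for every $T$.

By \eqref{eq:final}, outside an event whose limiting probability vanishes as $K\to\infty$, the envelopes on each side are within $o(H)$ of the corresponding local function $g^+$. The four limits are therefore independent.
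\end{proof}

\appendix

\section{Tilted excursions and the Ferrari--Spohn diffusion}\label{app}

The facts in this appendix are standard; compare \cite{ISV}. The operator $\mathcal L=\frac12\frac{d^2}{dr^2}-\kappa r$ on $L^2(0,\infty)$, with Dirichlet boundary condition, has discrete spectrum. Its top eigenvalue is simple and equals $-\mathsf a_0$, where $\mathsf a_0=2^{-1/3}\omega_1\kappa^{2/3}$. The corresponding eigenfunction is $\varphi_0$. Since $X(0)$ has density proportional to $\varphi_0^2$, first-order perturbation theory gives
\[
\mathbb EX(0)=\frac{d\mathsf a_0}{d\kappa}=\frac23\,\omega_1(2\kappa)^{-1/3}.
\]

\begin{lemma}\label{lem:FS}
As $\ell\to\infty$, the restriction of $\mathbf P_\ell$ to $[-T,T]$ converges in total variation to the law of $X|_{[-T,T]}$.
\end{lemma}

\begin{proof}
Let $\mathbf W$ be Wiener measure on $[-T,T]$ with Lebesgue initial distribution. For a nonzero $f\ge0$ in $L^2(0,\infty)$, let $\mathbf Q_f$ be the probability measure proportional to
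\[
f(\omega_{-T})f(\omega_T)\,\mathbf 1_{\{\omega>0\}}\,e^{-\kappa\int\omega}\,\mathbf W(d\omega).
\]
By the Feynman--Kac formula and the boundedness of $e^{2T\mathcal L}$, the map $f\mapsto\mathbf Q_f$ is continuous from $L^2$ to total variation. The law of $X|_{[-T,T]}$ is $\mathbf Q_{\varphi_0}$, by the ground-state transform.

Apply the Markov property of the excursion at the times $\pm(\ell-1)$. For $\ell>T+1$, this shows that the restriction of $\mathbf P_\ell$ is $\mathbf Q_{f_\ell}$, where
\[
f_\ell=e^{(\ell-1-T)(\mathcal L+\mathsf a_0)}f,\qquad f(r)=re^{-r^2/2}\,\mathbb E\,e^{-\kappa\int_0^1\mathfrak b_r}.
\]
Here $\mathfrak b_r$ is a three-dimensional Bessel bridge from $0$ to $r$ in unit time. The function $f$ is positive and square integrable. By the spectral theorem, $f_\ell$ converges in $L^2$ to a positive multiple of $\varphi_0$.
\end{proof}

\end{document}
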